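\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fe}{\mathfrak e}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Unconditional scattering]{Unconditional Scattering for the
Energy-Supercritical Klein-Gordon Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the long time behavior of arbitrary finite energy data for
$u_{tt}-\Delta u+u+|u|^{p-1}u=0$, for every energy-supercritical power
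in dimensions $d\ge4$ and for $5<p<31/3$ in dimension three. No
symmetry, smallness, spatial decay or a priori bound is assumed. Every
weak solution that obeys the local conservation laws, with a possible
defect measure, converges to a free wave in $H^s\times H^{s-1}$ for all
$s<1$, and its potential energy tends to zero. The convergence holds in
the energy norm inside every timelike cone. Such solutions exist for all
finite energy data, they include all global strong solutions, and every
free wave of finite energy occurs as a limit. For all odd supercritical
powers and all $d\ge3$, we also show that a global strong solution which
fails to scatter in the critical space must grow polynomially in every
higher Sobolev norm. The proofs combine an interaction Morawetz estimate
on null hyperplanes, a double Duhamel argument and the dilation identity.
\end{abstract}

\begin{center}
\begin{minipage}{120mm}
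{\small {\bf Key Words:} Klein-Gordon equation; scattering theory;
energy supercritical; weak solutions; interaction Morawetz estimate.}\\
{\small {\bf AMS Classification:} 35L71, 35P25, 35B40.}
\end{minipage}
\end{center}

\section{Introduction}

We study the behavior for large times of real solutions to
\begin{equation}\label{equ}
\begin{cases}
u_{tt}-\Delta u+u+f(u)=0,\qquad (t,x)\in\R\times\R^d,\ d\ge3,\\
(u,u_t)|_{t=0}=(u_0,u_1)\in\mathcal H:=(H^1\cap L^{p+1})\times L^2,
\end{cases}
\end{equation}
where $f(u)=|u|^{p-1}u$. Writing $F(u)=|u|^{p+1}/(p+1)$, the energy is
\[
E(u,u_t)=\int_{\R^d}\Big(\frac12\big(u_t^2+|\nabla u|^2+u^2\big)+F(u)\Big)dx .
\]
The scaling of the massless equation singles out the regularity
$s_c=\frac d2-\frac2{p-1}$. Throughout the paper we assume
\[
p>1+\frac4{d-2},\qquad\text{that is,}\qquad s_c>1 .
\]

Large data scattering for the defocusing Klein-Gordon equation goes back
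to Morawetz and Strauss \cite{MS}. It was established in the energy space
by Brenner \cite{Br} and Ginibre and Velo \cite{GV} for
$1+\frac4d<p<1+\frac4{d-2}$, and by Nakanishi \cite{Na} at the upper
endpoint. Beyond that endpoint, the general scattering theorems carry a
hypothesis. Following the work of Kenig and Merle \cite{KM}, Killip and
Visan \cite{KV} and Bulut \cite{Bu} on the wave equation, Miao and Zheng
\cite{MZ} treated \eqref{equ} with $p=3$ and $d\ge5$. They showed that a
solution is global and scatters provided it stays bounded in
$H^{s_c}\times H^{s_c-1}$. No conservation law controls this norm.

One should not expect to remove the hypothesis within the class of strong
solutions. For the massless equation, Cadiot, Ionescu and Palasek
\cite{CIP} and Shao, Wei and Zhang \cite{SWZ} have recently found smooth
real solutions which blow up in finite time. The examples of \cite{CIP}
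include the cubic equation in dimensions $d\ge9$. On the other hand,
\eqref{equ} has a global weak solution for all data in $\mathcal H$, by
the work of Segal \cite{Se} and Strauss \cite{St70}. The unconditional
form of the scattering problem therefore asks whether these solutions
decay and become free, whatever singularities they pass through. It is
classical that the solution, pulled back by the free flow, has a weak
limit; see \cite{St} and Lemma \ref{weak} below. This does not exclude a
soliton-like part, or even a part which returns to a concentrated state
infinitely often. To our knowledge no convergence in norm was known for
general data.

We first specify the solutions. Let $\Box=\pa_t^2-\Delta$ and
$\pa u=(u_t,\nabla u)$. A smooth solution satisfies local conservation
laws which involve only $u^2$ and the quantities
\begin{equation}\label{classical}
A=\pa u\otimes\pa u,\qquad V=F(u),\qquad W=uf(u)-2F(u).
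\end{equation}
Weak limits of these quantities may contain defect measures, and we allow
for them.

\begin{definition}[Admissible solution]\label{def}
Let $(u,u_t):\R\to\mathcal H$ be bounded and weakly continuous, and let
$u$ solve the equation in the sense of distributions. We call $u$
admissible if there are constants $E,\kappa>0$, Radon measures $V,W$, and
a symmetric matrix $A=(A_{\alpha\beta})_{0\le\alpha,\beta\le d}$ of Radon
measures on $\R^{1+d}$ with the following properties. Put
\[
e=\tfrac12(\tr A+u^2)+V,\qquad m_j=-A_{0j},\qquad \cL=A_{00}-e .
\]
\begin{enumerate}
\item $A\ge\pa u\otimes\pa u$ as quadratic forms, $V\ge F(u)$, and
$\kappa V\le W\le\kappa^{-1}V$.
\item $e(I\times\R^d)\le E|I|$ for every interval $I$.
\item In the sense of distributions, with Latin indices running from $1$
to $d$,
\begin{gather}
\pa_te+\dv m=0,\qquad \pa_tm_j+\pa_kA_{jk}+\pa_j\cL=0,\label{cons}\\
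\cL=\tfrac14\Box(u^2)+\tfrac12W.\label{lag}
\end{gather}
\end{enumerate}
\end{definition}

The usual truncation of the nonlinearity produces an admissible solution
for all data in $\mathcal H$. Every strong solution on $[0,\infty)$ is the
restriction of an admissible one. Both facts are proved in Proposition
\ref{exist}. By a free wave we mean a solution of $\Box v+v=0$ with data
in $H^1\times L^2$. For $t>0$ we set
\[
b_t(x)=\frac{x}{\max(t,|x|)} .
\]
Our main result is the following.

\begin{theorem}\label{main}
Let $d\ge4$ and $p>1+\frac4{d-2}$, or let $d=3$ and $5<p<\frac{31}3$. For
every admissible solution $u$ there is a unique free wave $v$ such that
the remainder $\eta=u-v$ satisfies, as $t\to+\infty$,
\begin{gather}
\|(\eta,\eta_t)(t)\|_{H^s\times H^{s-1}}\to0\qquad\text{for every }s<1,
\label{main1}\\
\int_{\R^d}|u(t,x)|^{p+1}dx\to0,\label{main2}\\
\int_{\R^d}\Big((\eta_t+b_t\cdot\nabla\eta)^2+|\nabla\eta|^2
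-(b_t\cdot\nabla\eta)^2+\eta^2\Big)dx\to0.\label{main3}
\end{gather}
In particular, the energy of $\eta$ in $\{|x|\le ct\}$ tends to zero for
every $c<1$. The analogous statements hold as $t\to-\infty$.
\end{theorem}

The theorem covers the cubic equation in all the dimensions considered in
\cite{MZ}, and the equations with $u^7$ and $u^9$ in $\R^3$. For solutions
which conserve energy it has the following consequence.

\begin{corollary}\label{cor}
Let $(d,p)$ be as in Theorem \ref{main}, and let $u$ be an admissible
solution whose energy is constant for $t\ge0$. Then either $u$ scatters
forward in $H^1\times L^2$, or
$\|(u,u_t)(t)\|_{H^s\times H^{s-1}}\to\infty$ as $t\to+\infty$ for every
$s>1$.
\end{corollary}

There is no restriction on the free waves which arise.

\begin{theorem}\label{onto}
Let $d\ge3$ and $p>1+\frac4{d-2}$. For every free wave $v$ there is an
admissible solution $u$ with
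$\|(u-v,u_t-v_t)(t)\|_{H^1\times L^2}\to0$ as $t\to+\infty$.
\end{theorem}

Our last result concerns scattering in the critical space, as in
\cite{MZ}. At the cost of arbitrarily little extra regularity, it replaces
boundedness by polynomial growth. It has no upper restriction on $p$ in
dimension three. Strong solutions are defined in Section 2.1.

\begin{theorem}\label{gap}
Let $d\ge3$, let $p>1+\frac4{d-2}$ be an odd integer, and let $s>s_c$.
There is $\delta=\delta(d,p,s)>0$ with the following property. If a strong
solution on $[0,\infty)$ does not scatter forward in
$H^{s_c}\times H^{s_c-1}$, then
\[
\|(u,u_t)(t)\|_{H^s\times H^{s-1}}\ge t^\delta
\]
for all $t$ outside a set of asymptotic density zero.
\end{theorem}

\begin{remark}
Theorem \ref{main} leaves two questions open. We do not prove
\eqref{main1} for $s=1$. By \eqref{main1} and \eqref{main3}, the only
possible obstruction is energy which escapes to infinite frequency while
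moving outward at the speed of light. We also do not treat $d=3$,
$p\ge31/3$. This restriction comes from our estimates, and we have no
reason to think it is sharp. No uniqueness or regularity of weak solutions
is claimed.
\end{remark}

\noindent{\bf The outline of the proof of Theorem \ref{main}:}
A weak solution has no stability theory, so concentration compactness is
not available. We argue instead in three steps, using only the
conservation laws and the dispersion of low frequencies.

First, we integrate \eqref{cons} along a family of parallel null lines.
The result has the same form as the mass and momentum laws of a defocusing
Schr\"odinger equation in $d-1$ variables. This reflects the Galilean
structure of light-front coordinates, which is familiar in physics
\cite{Su}. We can then use the interaction Morawetz functional of
Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT1}. We regularize
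its weight at a scale depending on the time interval, as was done for the
planar Schr\"odinger equation in \cite{CGT}. (A different functional for
the wave equation, defined at equal times, appears in Dodson's paper
\cite{Do}.) The outcome is
\begin{equation}\label{intro}
\int_I\int_{\R^d}|u|^r\,dx\,dt\lesssim|I|^{1-\gamma},\qquad 2<r<p+1,
\end{equation}
for some $\gamma>0$, on every time interval with $|I|\ge1$.

Second, we pair the Duhamel formulas from the past and from the future, an
idea from \cite{CKSTT2,Ta}. Thanks to \eqref{intro}, the double integral
converges at bounded frequencies, even in low dimensions. This gives
$\eta(t)\to0$ in $L^2$ in time average.

Third, we remove the average. The dilation identity expresses a coercive
quantity at time $T$ as the mean of $\|u(t)\|_2^2$ over $[0,T]$, up to
$o(1)$. Subtracting the same identity for $v$ gives \eqref{main2} and
\eqref{main3}.

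Section 2 collects linear estimates and the basic properties of admissible
solutions. The three steps occupy Sections 3, 4 and 5. Theorems \ref{onto}
and \ref{gap} are proved in Section 6.

We end the introduction with some notation. We write $\|\cdot\|_r$ for the
norm of $L^r(\R^d)$, $\langle\cdot,\cdot\rangle$ for the scalar product of
$L^2$, and $\langle x\rangle=(1+|x|^2)^{1/2}$. Let
$\omega=(1-\Delta)^{1/2}$. To a real function $u$ we associate
\[
\vec u=\omega u-iu_t,\qquad z(t)=e^{-it\omega}\vec u(t).
\]
Thus $\|\vec u\|_2=\|(u,u_t)\|_{H^1\times L^2}$, and \eqref{equ} becomes
\begin{equation}\label{duh}
z'(t)=ie^{-it\omega}f(u(t)).
\end{equation}
For $N\ge1$, $P_{\le N}$ is a smooth radial cutoff to frequencies
$|\xi|\lesssim N$. Implicit constants may depend on $d,p,E,\kappa$ and on
the exponents involved.

\section{Preliminaries}

\subsection{Linear estimates and strong solutions}
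We use the standard dispersive estimate \cite{Br,GV}
\begin{equation}\label{disp}
\|P_{\le N}e^{it\omega}g\|_{\mu'}\lesssim
N^{C}\langle t\rangle^{-d(\frac1\mu-\frac12)}\|g\|_\mu,
\qquad1\le\mu\le2,
\end{equation}
with $C=C(d)$. The rest of this subsection is needed only for the
statements about strong solutions. Let $p$ be an odd integer, and put
\[
q=\tfrac{2(d+1)}{d-1},\qquad \bar q=\tfrac{(p-1)(d+1)}2,\qquad
X(I)=L^q\big(I;W^{s_c-\frac12,q}\big)\cap L^{\bar q}(I\times\R^d).
\]
The Strichartz estimates (see \cite{Br,GV} and \cite[Lemma 2.2]{MZ}) give
\begin{equation}\label{str0}
\|e^{it\omega}g\|_{L^{2(d+2)/d}(\R^{1+d})}\lesssim\|g\|_{H^{1/2}}
\end{equation}
and, if $\Box u+u=G$ on an interval $I$ containing $t_0$,
\begin{equation}\label{str}
\|u\|_{X(I)}+\|\vec u\|_{L^\infty(I;H^{s_c-1})}\lesssim
\|\vec u(t_0)\|_{H^{s_c-1}}+\|G\|_{L^{q'}(I;W^{s_c-\frac12,q'})}.
\end{equation}
Since $\frac1{q'}=\frac1q+\frac{p-1}{\bar q}$, the fractional product rule
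yields
\begin{equation}\label{nl}
\|f(u)\|_{L^{q'}(I;W^{s_c-\frac12,q'})}\lesssim\|u\|_{X(I)}^p .
\end{equation}
A \emph{strong solution} on $I$ is a solution of \eqref{duh} with
$\vec u\in C(I;H^{s_c-1})$ and $u\in X(J)$ for every compact $J\subset I$.
For $p=3$ this is the class of \cite{MZ}.

Strong solutions have finite energy, by Sobolev embedding. They also
satisfy
\begin{equation}\label{l1l2}
f(u)\in L^1_{\rm loc}(I;L^2).
\end{equation}
For $d\ge4$ this holds because $\bar q\ge2p$. For $d=3$ it holds because
\eqref{str} remains true with $X$ replaced by $L^a_tL^{2p}_x$, where
$a=\frac{2p(p-1)}{p+3}\ge p$.

\subsection{Construction of admissible solutions}
We return to real $p>1+\frac4{d-2}$. Put $p_0=\frac d{d-2}$, and define
\[
f_n(u)=f(u)\ \text{ if }|u|\le n,\qquad
f_n(u)=n^{p-p_0}|u|^{p_0-1}u\ \text{ if }|u|>n .
\]
Let $F_n(u)=\int_0^uf_n$. On $(0,\infty)$ the function $f_n(u)/u^{p_0}$ is
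nondecreasing and $f_n(u)/u^p$ is nonincreasing. Hence
\begin{equation}\label{trunc}
(p_0+1)F_n\le uf_n\le(p+1)F_n,\qquad F_n\le F,\qquad
|f_n|^{\frac{p+1}p}\le uf_n .
\end{equation}
The map $f_n:H^1\to L^2$ is Lipschitz on bounded sets. So the truncated
equation $\Box u+u+f_n(u)=0$ is globally well posed in $H^1\times L^2$,
and it conserves its energy $E_n$, defined with $F_n$ in place of $F$.

\begin{proposition}\label{exist}
\begin{enumerate}
\item Let $u_n$ solve the $n$-th truncated equation, with
$\limsup E_n(u_n)\le E$. Along a subsequence,
$\vec u_n(t)\rightharpoonup\vec u(t)$ in $L^2$ for every $t$, where $u$ is
admissible with constant $E$.
\item For all data in $\mathcal H$ there is an admissible solution.
\item A strong solution on $[0,\infty)$ conserves energy and extends to an
admissible solution.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider first a finite energy solution of $\Box u+u+g(u)=0$, where $g=f$
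or $g=f_n$, such that $g(u)\in L^1_{\rm loc}L^2$. Let $G$ be the primitive
of $g$ vanishing at $0$. Mollify the equation in $x$, multiply it by the
mollifications of $u_t$, $\pa_ju$ and $u$, and remove the mollifier. The
nonlinear terms converge in $L^1_{\rm loc}$ to
$g(u)\pa_\alpha u=\pa_\alpha G(u)$ and to $ug(u)$. Thus \eqref{cons} and
\eqref{lag} hold with the quantities \eqref{classical}, built from $g$ and
$G$.

(1) By \eqref{trunc}, $f_n(u_n)$ is bounded in $L^\infty_tL^{(p+1)/p}_x$.
Hence $\vec u_n$ is bounded in $L^2$ and weakly equicontinuous in time.
Along a subsequence it converges weakly for every $t$, and $u_n\to u$ in
$L^2_{\rm loc}$ and almost everywhere. It follows that
$f_n(u_n)\rightharpoonup f(u)$, so $u$ solves the equation. Let $A,V,W$ be
vague limits of $\pa u_n\otimes\pa u_n$, $F_n(u_n)$ and
$u_nf_n(u_n)-2F_n(u_n)$. Condition (1) of Definition \ref{def} follows
from convexity, Fatou's lemma and \eqref{trunc}. Conditions (2) and (3)
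pass to the limit, since they are linear in $A,V,W$ and $u^2$.

(2) Apply (1) to the solutions with fixed data $(u_0,u_1)$. Their energy
and momentum densities are vaguely equicontinuous in time. So the traces
of $e$ and $m$ at $t=0$ are the classical densities of $(u_0,u_1)$.

(3) By \eqref{l1l2}, the first paragraph applies for $t\ge0$. For $t\le0$
use the solution from (2) with the same data. The traces of $e$, $m$, $u$
and $u_t$ agree at $t=0$, so \eqref{cons} and \eqref{lag} hold across
$t=0$.
\end{proof}

\subsection{Consequences of the conservation laws}
Fix an admissible solution. The measures $A,V,W,\cL$ are dominated by a
multiple of $e$, and $|m|\le e$. By \eqref{cons} we may write $e=e_t\,dt$
and $m=m_t\,dt$, where $e_t$ and $m_t$ are vaguely continuous in $t$ and
$e_t(\R^d)\le E$. Since the masses are bounded, we may test \eqref{cons}
and \eqref{lag} with functions of $x$ that are bounded together with their
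derivatives. In particular, for such a function $\zeta$,
\begin{equation}\label{lagint}
\int_0^T\!\!\int\zeta\,d\cL=\frac12\int_0^T\!\!\int\zeta\,dW
-\frac14\int_0^T\!\!\int\Delta\zeta\,u^2\,dx\,dt+O(\|\zeta\|_\infty).
\end{equation}
The last term is $\frac12\big[\int\zeta uu_t\,dx\big]_0^T$.

For a continuous vector field $b$ on $\R^d$ with $|b|\le1$, define the
nonnegative quadratic form
\begin{align*}
\cQ_b(u)&=\int\Big(\frac12\big(u_t^2+|\nabla u|^2+u^2\big)
+u_t\,b\cdot\nabla u\Big)dx\\
&=\frac12\int\Big((u_t+b\cdot\nabla u)^2+|\nabla u|^2
-(b\cdot\nabla u)^2+u^2\Big)dx .
\end{align*}

\begin{lemma}\label{basic}
For every $t$ and every such $b$,
\begin{equation}\label{lsc}
\cQ_b(u(t))+\int F(u(t))\,dx\le\int(de_t-b\cdot dm_t).
\end{equation}
Moreover,
\begin{gather}
\lim_{R\to\infty}\ \sup_{t\ge0}\ e_t\big(\{|x|>t+R\}\big)=0,\label{fsp}\\
\lim_{T\to\infty}\frac1TV\big([0,T]\times\R^d\big)=0.\label{meanV}
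\end{gather}
\end{lemma}

\begin{proof}
Insert a compactly supported cutoff $\zeta(x)\ge0$ in both sides of
\eqref{lsc}. The inequality holds for almost every $t$, because
$\frac12\tr D+b_jD_{0j}\ge0$ for the nonnegative matrix
$D=A-\pa u\otimes\pa u$. Its right side is continuous in $t$ and its left
side is lower semicontinuous, so it holds for every $t$. Now let
$\zeta\uparrow1$.

Let $h$ be smooth and nondecreasing, with $h=0$ on $(-\infty,R-1]$ and
$h=1$ on $[R,\infty)$, where $R>1$. As $|m|\le e$, the function
$\int h(|x|-t)\,de_t$ is nonincreasing for $t\ge0$. This gives
\eqref{fsp}.

For \eqref{meanV} we use the classical argument of Morawetz \cite{Mo}.
With $a=\langle x\rangle$, the momentum law gives
\[
\Big[\int\nabla a\cdot dm_t\Big]_0^T
=\int_0^T\!\!\int\big(\pa_j\pa_ka\,dA_{jk}+\Delta a\,d\cL\big).
\]
Here $\nabla^2a\ge0$, $\Delta a\ge\langle x\rangle^{-1}$ and
$\Delta^2a\le0$. By \eqref{lagint},
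$\int_0^\infty\!\int\langle x\rangle^{-1}dV<\infty$. Therefore
\[
\frac1TV\big([0,T]\times\{|x|\le2T\}\big)\lesssim
\int_0^\infty\!\!\int\min\Big(1,\frac{\langle x\rangle}T\Big)
\frac{dV}{\langle x\rangle}\longrightarrow0 .
\]
The region $|x|>2T$ is handled by \eqref{fsp}.
\end{proof}

\section{Interaction Morawetz estimate}

In this section $u$ is admissible, $d\ge3$, and $p$ is any supercritical
power. We write $Y=(t,x)$. Let $\phi(Y)=\exp(-\epsilon\langle Y\rangle)$,
with $\epsilon=\epsilon(d)>0$ so small that $|\Box\phi|\le\phi$. We
measure the energy near a point of space-time by
\[
\fe=\phi*e .
\]
This function is bounded, and its values at points a bounded distance
apart are comparable.

\subsection{The estimate on null hyperplanes}

\begin{proposition}\label{IM}
For every interval $I$ of length $\tau\ge1$,
\[
\int_{I\times\R^d}\fe\,dV\lesssim\tau^{1/3}.
\]
\end{proposition}

\begin{proof}
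{\bf Step 1: reduction to null derivatives.}
Since $2\cL=A_{00}-\sum_kA_{kk}-u^2-2V$, identity \eqref{lag} gives
$u^2+2V\le A_{00}-\frac12\Box(u^2)$. Convolving with $\phi$ and using
$|\Box\phi|\le\phi$, we get $\phi*(\frac12u^2+2V)\le\phi*A_{00}$. Hence
\[
\fe\lesssim\phi*\tr A\lesssim\sum_L\phi*A(L,L),
\]
where $L$ runs over the $2d$ null vectors $\pa_t\pm\pa_k$. By symmetry it
suffices to consider $L=\pa_t+\pa_1$. We put $\underline L=\pa_t-\pa_1$.

Choose a smooth $\chi=\chi(t)$ with values in $[0,1]$, equal to $1$ within
distance $\tau$ of $I$, vanishing beyond distance $2\tau$, and satisfying
$|\chi'|\lesssim\tau^{-1}$. On $I\times\R^d$ we have
$\phi*((1-\chi)A(L,L))\lesssim\exp(-\epsilon\tau)$. As
$V(I\times\R^d)\le E\tau$ and $V\lesssim W$, it is enough to prove
\begin{equation}\label{goal}
\int\phi*\big(\chi A(L,L)\big)\,\chi\,dW\lesssim\tau^{1/3}.
\end{equation}

{\bf Step 2: integration along null lines.}
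Let $\pi$ be the projection along $L$,
\[
\pi(t,x)=(\sigma,y),\qquad\sigma=t-x_1,\quad y=(x_2,\dots,x_d).
\]
It is proper on the support of $\chi$, and the push-forward satisfies
$\pi_*\pa_t=\pa_\sigma\pi_*=-\pi_*\pa_1$. Let
$\psi(Z)=c\exp(-\epsilon\langle Z\rangle/2)$, for $Z=(\sigma,y)$, have
integral one. For a finite measure $\mu$ on $\R^{1+d}$, write
$[\mu]=\psi*\pi_*\mu$. This is a smooth function, and it is integrable
together with all its derivatives. For $2\le k,l\le d$ define
\begin{gather*}
\varrho=[\chi A(L,L)],\qquad j_k=-[\chi A(L,\pa_k)],\qquad
B_{kl}=[\chi A_{kl}],\\
w=[\chi W],\qquad\rho=[\chi u^2].
\end{gather*}
Since $A\ge0$, we have the pointwise inequality
\begin{equation}\label{cs}
(j\cdot\xi)^2\le\varrho\,B(\xi,\xi),\qquad\xi\in\R^{d-1}.
\end{equation}

Multiply \eqref{cons} by $\chi$ and apply $[\,\cdot\,]$. With $k,l\ge2$,
we obtain
\begin{align}
\pa_\sigma[\chi(e-m_1)]+\pa_k[\chi m_k]&=[\chi'e],\label{p0}\\
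\pa_\sigma[\chi(m_1-A_{11}-\cL)]+\pa_k[\chi A_{1k}]&=[\chi'm_1],
\label{p1}\\
\pa_\sigma[\chi(m_k-A_{1k})]+\pa_l[\chi A_{kl}]+\pa_k[\chi\cL]
&=[\chi'm_k].\label{p2}
\end{align}
We have $e-2m_1+A_{11}+\cL=A(L,L)$ and $m_k-A_{1k}=-A(L,\pa_k)$. Also
$\Box=L\underline L-\Delta_y$ and $\pi_*L=0$, so \eqref{lag} gives
\[
[\chi\cL]=\tfrac12w-\tfrac14\Delta_y\rho+g_2,\qquad
g_2=-\tfrac12[\chi'u\,\underline Lu].
\]
Subtracting \eqref{p1} from \eqref{p0}, and rewriting \eqref{p2}, we reach
the system
\begin{equation}\label{red}
\begin{aligned}
&\pa_\sigma\varrho+\dv_yj=g_0,\\
&\pa_\sigma j+\dv_yB+\nabla_y\big(\tfrac12w-\tfrac14\Delta_y\rho+g_2\big)
=g_1,
\end{aligned}
\end{equation}
where $g_0=[\chi'(e-m_1)]$ and $g_1=([\chi'm_k])_{k\ge2}$. The energy
bound gives
\begin{equation}\label{b1}
\|(g_0,g_1,g_2)\|_{L^1_{\sigma,y}}\lesssim1,\qquad
\|\rho\|_{L^1_{\sigma,y}}\lesssim\tau .
\end{equation}
Finally, $e-m_1=\frac12\big(A(L,L)+\sum_{k\ge2}A_{kk}+u^2\big)+V$. Hence
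$\varrho+|j|\lesssim[\chi(e-m_1)]$, and integration of \eqref{p0} yields
\begin{equation}\label{b2}
\sup_\sigma\int(\varrho+|j|)\,dy\lesssim\|[\chi'e]\|_{L^1_{\sigma,y}}
\lesssim1 .
\end{equation}

{\bf Step 3: the interaction functional.}
Let $R\ge1$ and $a(y)=(R^2+|y|^2)^{1/2}$ on $\R^{d-1}$. Then $a$ is even
and convex, $|\nabla a|\le1$, $\Delta a\lesssim R^{-1}$ and
$|\Delta^2a|\lesssim R^{-3}$. Moreover $\Delta a\gtrsim R^{-1}$ for
$|y|\le1$. Set
\[
M(\sigma)=\iint\nabla a(y-y')\cdot j(\sigma,y)\,\varrho(\sigma,y')
\,dy\,dy'.
\]
We omit $\sigma$ and evaluate the derivatives of $a$ at $y-y'$. By
\eqref{red},
\begin{align*}
M'={}&\iint\pa_k\pa_la\,\big(B_{kl}(y)\varrho(y')-j_k(y)j_l(y')\big)
+\frac12\iint\Delta a\,w(y)\varrho(y')\\
&+\iint\Big(\Delta a\,g_2(y)-\frac14\Delta^2a\,\rho(y)\Big)\varrho(y')
+\iint\nabla a\cdot\big(g_1(y)\varrho(y')+j(y)g_0(y')\big).
\end{align*}
The first integral is nonnegative. To see this, symmetrize it in $y$ and
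$y'$, diagonalize $\nabla^2a$, and note that by \eqref{cs}
\[
B(y)(\xi,\xi)\,\varrho(y')+B(y')(\xi,\xi)\,\varrho(y)
\ge2\,(j(y)\cdot\xi)(j(y')\cdot\xi).
\]
Both $M$ and $M'$ are integrable, so $\int M'\,d\sigma=0$. From \eqref{b1}
and \eqref{b2} we conclude that
\[
\frac1R\int\!\!\iint_{|y-y'|\le1}w(\sigma,y)\varrho(\sigma,y')
\,dy\,dy'\,d\sigma\lesssim1+\frac\tau{R^3}.
\]
The values of $\varrho$ at points a bounded distance apart are comparable,
because the same is true of $\psi$. So the triple integral is bounded from
below by a multiple of $\int\varrho\,d\pi_*(\chi W)$. Since
$\phi\lesssim\psi\circ\pi$, we also have
$\phi*(\chi A(L,L))\lesssim\varrho\circ\pi$. The choice $R=\tau^{1/3}$ now
gives \eqref{goal}.
\end{proof}

\subsection{Decay in time average}
Proposition \ref{IM} controls $u$ where the local energy is not too small.
On the remaining region we use Sobolev embedding.

\begin{proposition}\label{decay}
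For each $2<r<p+1$ there is $\gamma=\gamma(d,p,r)\in(0,1)$ such that
\[
\int_I\|u(t)\|_r^r\,dt\lesssim|I|^{1-\gamma}
\qquad\text{whenever }|I|\ge1 .
\]
If $d=3$ and $r=p<\frac{31}3$, we may take $\gamma>\frac14$.
\end{proposition}

\begin{proof}
We may assume that $\tau=|I|$ is an integer. Tile $I\times\R^d$ by unit
cubes $Q=I_Q\times Q'$, and let $\fe_Q$ be the value of $\fe$ at the center
of $Q$. Then $\fe_Q\lesssim1$, and
$\sum_Q\fe_Q\lesssim\int_{I\times\R^d}\fe\lesssim\tau$. Testing the energy
law with a cutoff adapted to $Q'$ gives
$e_t(Q')\lesssim e(I_Q\times2Q')\lesssim\fe_Q$ for $t\in I_Q$. Therefore
\[
\|u(t)\|_{H^1(Q')}^2\lesssim\fe_Q\qquad\text{for almost every }t\in I_Q .
\]

For integers $n\ge-C$, let $\Omega_n$ be the union of the cubes with
$2^{-n}\le\fe_Q<2^{1-n}$. Choose $r_0$ with $2<r_0<r$ and
$r_0\le\frac{2d}{d-2}$. By Sobolev embedding on each cube,
\[
\iint_{\Omega_n}|u|^{r_0}\lesssim\sum_{Q\subset\Omega_n}\fe_Q^{r_0/2}
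\lesssim\tau\,2^{-n(\frac{r_0}2-1)} .
\]
By the energy bound and Proposition \ref{IM},
\[
\iint_{\Omega_n}|u|^{p+1}\lesssim V(\Omega_n)
\lesssim\tau\min\big(1,2^n\tau^{-2/3}\big).
\]
Write $r=\vartheta(p+1)+(1-\vartheta)r_0$. For $0<\lambda\le\vartheta$,
H\"older's inequality gives
\[
\iint_{\Omega_n}|u|^r\lesssim
\tau\,\big(2^n\tau^{-2/3}\big)^\lambda\,
2^{-n(\frac{r_0}2-1)(1-\vartheta)} .
\]
We can sum over $n$ if $\lambda<(\frac{r_0}2-1)(1-\vartheta)$. This proves
the estimate with $\gamma=\frac23\lambda$.

For $d=3$ and $r=p$, take $r_0=\min(p-1,6)$. Then
$1-\vartheta=(p+1-r_0)^{-1}\le\frac12$. The number
$(\frac{r_0}2-1)(1-\vartheta)$ equals $\frac{p-3}4$ if $p\le7$, and
$\frac2{p-5}$ if $p\ge7$. It exceeds $\frac38$ when $5<p<\frac{31}3$, so we
can choose $\lambda>\frac38$.
\end{proof}

\section{Scattering in time average}

We begin by identifying the free wave.

\begin{lemma}\label{weak}
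For every admissible solution, $z(t)$ converges weakly in $L^2$ to a limit
$z_+$ as $t\to+\infty$.
\end{lemma}

\begin{proof}
Let $\hat\varphi\in C_c^\infty$. By \eqref{duh} and \eqref{disp},
\begin{equation}\label{weakrate}
\Big|\frac d{dt}\langle z(t),\varphi\rangle\Big|
\le\|f(u(t))\|_{\frac{p+1}p}\|e^{it\omega}\varphi\|_{p+1}
\lesssim_\varphi\langle t\rangle^{-d(\frac12-\frac1{p+1})}.
\end{equation}
The right side is integrable, precisely because $p>1+\frac4{d-2}$. Such
$\varphi$ are dense in $L^2$, and $z$ is bounded.
\end{proof}

From now on $v$ is the free wave with $\vec v(t)=e^{it\omega}z_+$, and
$\eta=u-v$.

\begin{proposition}\label{mean}
Let $(d,p)$ be as in Theorem \ref{main}. Then
\[
\lim_{T\to\infty}\frac1T\int_0^T\|\eta(t)\|_2^2\,dt=0 .
\]
\end{proposition}

\begin{proof}
If $p>2$, let $r=p$. If $p\le2$, which forces $d\ge7$, let $r$ be slightly
larger than $2$. In both cases $2<r<p+1$ and $1\le r/p<2$. Put
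\[
\Lambda(t)=\|f(u(t))\|_{r/p}=\|u(t)\|_r^p,\qquad
\nu=d\Big(\frac pr-\frac12\Big).
\]
By Proposition \ref{decay} and H\"older's inequality, there is $\gamma>0$
with
\begin{equation}\label{lam}
\int_I\Lambda\,dt\lesssim|I|^{1-\gamma}\qquad\text{for }|I|\ge1 .
\end{equation}
We claim that
\begin{equation}\label{expo}
\nu+2\gamma>2 .
\end{equation}
If $p>2$ and $d\ge4$, then $\nu=d/2\ge2$. If $p\le2$, then $\nu$ is close
to $d(p-1)/2$, which exceeds $2$. If $d=3$, then $\nu=3/2$ and
$\gamma>1/4$. This proves \eqref{expo}.

Fix $N$ and write $P=P_{\le N}$. We have
\[
\|P(z(t)-z_+)\|_2^2=\big\langle P(z(t)-z(0)),P(z(t)-z_+)\big\rangle
+\big\langle P^2(z(0)-z_+),z(t)-z_+\big\rangle .
\]
The second term tends to zero by Lemma \ref{weak}. The first is the limit
of $\langle P(z(t)-z(0)),P(z(t)-z(t'))\rangle$ as $t'\to\infty$. By
\eqref{duh} and \eqref{disp}, it is bounded by a constant depending on $N$
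times
\[
D(t)=\int_0^t\!\!\int_t^\infty\langle s'-s\rangle^{-\nu}
\Lambda(s)\Lambda(s')\,ds'\,ds .
\]
Decomposing dyadically in $s'-s$, we find
\[
D(t)\lesssim\sum_{k\ge0}2^{-k\nu}\Lambda_k(t)^2,\qquad
\Lambda_k(t)=\int_{|s-t|\le2^k}\Lambda(s)\,ds .
\]
By \eqref{lam}, the $k$-th term is $O(2^{k(2-2\gamma-\nu)})$, uniformly in
$t$. These bounds are summable by \eqref{expo}. For fixed $k$, the function
$\Lambda_k$ is bounded, and its mean over $[0,T]$ tends to zero by
\eqref{lam}. Hence the mean of $D$ over $[0,T]$ tends to zero, and so does
the mean of $\|P(z(t)-z_+)\|_2^2$. Finally,
\[
\|\eta(t)\|_2\le\|\omega^{-1}(z(t)-z_+)\|_2
\le\|P(z(t)-z_+)\|_2+CN^{-1},
\]
and $N$ is arbitrary.
\end{proof}

\section{Extinction of the remainder}

In this section we pass from time averages to all large times. The first
lemma is the dilation identity.

\begin{lemma}\label{dil}
For every admissible solution, as $T\to\infty$,
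\begin{equation}\label{dilu}
\int(de_T-b_T\cdot dm_T)=\frac1T\int_0^T\|u(t)\|_2^2\,dt+o(1).
\end{equation}
For every free wave,
\begin{equation}\label{dilv}
\cQ_{b_T}(v(T))=\frac1T\int_0^T\|v(t)\|_2^2\,dt+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta(x)=\zeta_0(x/T)$, where $\zeta_0\in C_c^\infty$ takes values in
$[0,1]$ and equals $1$ on $\{|x|\le2\}$. Consider
\[
G(t)=\int\zeta\,(t\,de_t-x\cdot dm_t),\qquad0\le t\le T .
\]
We differentiate $G$ by means of \eqref{cons}. The terms containing
$\nabla\zeta$ are $O(e_t(\{|x|\ge2T\}))$, which is $o(1)$ uniformly in
$t\in[0,T]$ by \eqref{fsp}. The other terms are the integral of $\zeta$
against
\[
e-\sum_kA_{kk}-d\,\cL=u^2+2V-(d-1)\cL .
\]
By \eqref{meanV} and \eqref{lagint}, the contributions of $V$ and $\cL$ to
$G(T)-G(0)$ are $o(T)$. By \eqref{fsp}, we may replace $\zeta u^2$ by $u^2$
at the same cost. Also $G(0)=o(T)$, by dominated convergence. Thus
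\[
\frac{G(T)}T=\frac1T\int_0^T\|u(t)\|_2^2\,dt+o(1).
\]
The difference between $G(T)/T$ and the left side of \eqref{dilu} is
bounded by
\[
C\int_{|x|>T}\min\Big(\frac{|x|}T-1,\,1\Big)de_T\lesssim
\frac RT+e_T\big(\{|x|>T+R\}\big)
\]
for every $R>0$. It tends to zero by \eqref{fsp}, and \eqref{dilu}
follows. A free wave satisfies \eqref{cons} and \eqref{lag} with
$A=\pa v\otimes\pa v$ and $V=W=0$, so the same proof gives \eqref{dilv}.
\end{proof}

The second lemma says that $v$ and $\eta$ are asymptotically orthogonal.

\begin{lemma}\label{orth}
As $T\to\infty$,
\[
\cQ_{b_T}(u(T))=\cQ_{b_T}(v(T))+\cQ_{b_T}(\eta(T))+o(1).
\]
\end{lemma}

\begin{proof}
Let $\beta(D)$ be the Fourier multiplier with symbol
$-\xi/\langle\xi\rangle$. For $g\in L^2$ we have
\begin{equation}\label{vel}
\|b_Te^{iT\omega}g-e^{iT\omega}\beta(D)g\|_2\to0 .
\end{equation}
By density it suffices to check this when $\hat g\in C_c^\infty$. Then
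$\frac xTe^{iT\omega}g=e^{iT\omega}(\beta(D)g+\frac xTg)$. Moreover
$(\frac xT-b_T)e^{iT\omega}g$ is supported in $\{|x|\ge T\}$, and it tends
to zero in $L^2$ by nonstationary phase.

The cross term in $\cQ_{b_T}(v+\eta)$ is
\[
\operatorname{Re}\langle\vec v,\vec\eta\,\rangle
+\sum_k\int(b_T)_k\big(v_t\,\pa_k\eta+\eta_t\,\pa_kv\big)\,dx .
\]
The first term equals $\operatorname{Re}\langle z_+,z(T)-z_+\rangle$, and
it tends to zero. Let $v^k$ be the real free wave with
$\vec v^{\,k}=\beta_k(D)\vec v$. Apply \eqref{vel} to $g=z_+$ and to
$g=\pa_k\omega^{-1}z_+$, and take imaginary and real parts respectively.
This shows that $(b_T)_kv_t-v^k_t$ and $(b_T)_k\pa_kv-\pa_kv^k$ tend to
zero in $L^2$. Up to $o(1)$, the $k$-th term of the sum is therefore
\[
\int\big(v^k_t\,\pa_k\eta+\eta_t\,\pa_kv^k\big)\,dx .
\]
This is the bilinear form associated with the momentum, which is invariant
under the free flow. It is thus a fixed continuous real linear functional
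of $z(T)-z_+$, and it tends to zero by Lemma \ref{weak}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{mean}, the right sides of \eqref{dilu} and \eqref{dilv}
differ by $o(1)$. Together with \eqref{lsc}, this gives
\[
\cQ_{b_T}(u(T))+\int F(u(T))\,dx\le\cQ_{b_T}(v(T))+o(1).
\]
By Lemma \ref{orth},
\[
\cQ_{b_T}(\eta(T))+\int F(u(T))\,dx\to0 .
\]
Both terms are nonnegative, so \eqref{main2} and \eqref{main3} hold. In
particular $\|\eta(t)\|_2\to0$. Since $|\nabla b_t|\lesssim1/t$, we also
have
\[
\eta_t=(\eta_t+b_t\cdot\nabla\eta)-\dv(b_t\eta)+\eta\dv b_t\to0
\qquad\text{in }H^{-1}.
\]
This is \eqref{main1} for $s=0$, and interpolation with the energy bound
gives it for all $s<1$. The wave $v$ is unique because the free flow is
unitary on $L^2\times H^{-1}$. On $\{|x|\le ct\}$ we have $|b_t|\le c<1$,
so the integrand of \eqref{main3} controls the energy density of $\eta$
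there. Finally, Definition \ref{def} is invariant under time reversal.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Lemma \ref{weak} and \eqref{main2},
\[
\|z(t)-z_+\|_2^2=\|z(t)\|_2^2-\|z_+\|_2^2+o(1)
\longrightarrow2E(u_0,u_1)-\|z_+\|_2^2 .
\]
Suppose that $z(t_n)$ is bounded in $H^{s-1}$ for some $s>1$ and some
$t_n\to\infty$. Then $z_+\in H^{s-1}$, and interpolation with
\eqref{main1} gives $z(t_n)\to z_+$ in $L^2$. The limit above is then
zero.
\end{proof}

\section{Asymptotic states and strong solutions}

\subsection{Proof of Theorem \ref{onto}}
Write $\vec v(t)=e^{it\omega}z_+$. Choose $g_n\to z_+$ in $L^2$ with
$\hat g_n\in C_c^\infty$, and let $v_n$ be the free wave with
$\vec v_n(t)=e^{it\omega}g_n$. By \eqref{disp}, there are times
$t_n\to\infty$ such that $\int F(v_n(t_n))\,dx\to0$. Let $u_n$ solve the
$n$-th truncated equation with the same data as $v_n$ at time $t_n$. Then
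$E_n(u_n)\to\frac12\|z_+\|_2^2$. Proposition \ref{exist} provides an
admissible limit $u$, and
\begin{equation}\label{normle}
\|z(t)\|_2\le\|z_+\|_2\qquad\text{for all }t .
\end{equation}
By \eqref{trunc}, estimate \eqref{weakrate} holds for $u_n$ uniformly in
$n$. Integrate it from $t$ to $t_n$, and let $n\to\infty$. For
$\hat\varphi\in C_c^\infty$ we get
\[
|\langle z(t)-z_+,\varphi\rangle|\lesssim_\varphi
\int_t^\infty\langle t'\rangle^{-d(\frac12-\frac1{p+1})}dt' .
\]
So $z(t)\rightharpoonup z_+$, and \eqref{normle} makes the convergence
strong. \qed

\subsection{Proof of Theorem \ref{gap}}
As in the method of Dodson and Murphy \cite{DM}, we look for a time after
which the free evolution is small. By Proposition \ref{exist}, we may
apply Proposition \ref{decay} with $r=p$. Let $\gamma$ be the resulting
exponent, and put
\[
J(t)=\int_0^t\langle t-t'\rangle^{-d/2}\|u(t')\|_p^p\,dt' .
\]
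Since $d/2>1$, we have $\int_0^TJ\,dt\lesssim T^{1-\gamma}$ for $T\ge1$. By
Chebyshev's inequality on dyadic intervals, the set
$\mathcal B=\{t\ge1:J(t)>t^{-\gamma/2}\}$ has density zero. It suffices to
show that $u$ scatters if there are arbitrarily large times
$t_0\notin\mathcal B$ with
\begin{equation}\label{hyp}
\|\vec u(t_0)\|_{H^{s-1}}\le t_0^\delta .
\end{equation}

Take such a time, and let $I=[t_0,\infty)$. Let $\ell$ and $\ell_0$ be the
free waves with the same data as $u$ at the times $t_0$ and $0$. Put
$N=t_0^{2\delta/(s-s_c)}$ and split
\[
\ell=(1-P_{\le N})\ell+P_{\le N}\ell_0+\ell_1,\qquad
\ell_1=P_{\le N}(\ell-\ell_0).
\]
By \eqref{str} and \eqref{hyp},
\[
\|(1-P_{\le N})\ell\|_{X(I)}\lesssim N^{s_c-s}t_0^\delta=t_0^{-\delta}.
\]
Also $\|P_{\le N}\ell_0\|_{X(I)}\lesssim\|\ell_0\|_{X(I)}$, which tends to
zero as $t_0\to\infty$ because $\ell_0\in X(\R)$.

For the last piece, \eqref{duh} gives
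$\vec\ell_1(t)=i\int_0^{t_0}P_{\le N}e^{i(t-t')\omega}f(u(t'))\,dt'$. We
use \eqref{disp} with $\mu=1$, and \eqref{str0} with the energy bound, to
get
\[
\|\ell_1\|_{L^\infty(I\times\R^d)}\lesssim N^CJ(t_0)\le N^Ct_0^{-\gamma/2},
\qquad\|\ell_1\|_{L^{2(d+2)/d}(I\times\R^d)}\lesssim1 .
\]
Both $q$ and $\bar q$ exceed $2(d+2)/d$. Interpolation and Bernstein's
inequality therefore give
\[
\|\ell_1\|_{X(I)}\lesssim N^{C_1}t_0^{-c_1},
\]
where $C_1,c_1>0$ depend only on $d$ and $p$. Choose $\delta>0$ with
$2C_1\delta<c_1(s-s_c)$. Then $\|\ell\|_{X(I)}$ is as small as we please
when $t_0$ is large.

By \eqref{str} and \eqref{nl}, for every $T>t_0$,
\[
\|u\|_{X([t_0,T])}\le\|\ell\|_{X(I)}+C\|u\|_{X([t_0,T])}^p .
\]
The constant $C$ does not depend on the size of $\vec u(t_0)$. By
continuity in $T$, we obtain $u\in X(I)$. A second application of
\eqref{str} and \eqref{nl} shows that $z(t)$ is Cauchy in $H^{s_c-1}$ as
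$t\to\infty$. Hence $u$ scatters in $H^{s_c}\times H^{s_c-1}$. \qed

\end{document}
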